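\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\kbar}{\overline{k}}
\newcommand{\rH}{{\rm H}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\hot}{\widehat{\otimes}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title{On pro-nilpotent $\pi_1$ sections for twists of cyclic covers of $\bP^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pro-$p$ section conjecture, although false in general, holds for many proper curves with rational points over number fields. For a split hyperelliptic curve over $\Q$ of genus at least $12$ whose branch points avoid a thin set, $100\%$ of the quadratic twists have the property that every section of the geometrically pro-$2$ fundamental group comes from a Weierstrass point. There is a similar result for each prime $p$ and each number field containing the $p^{th}$ roots of unity. No local condition is imposed on the sections.
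\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's section conjecture says that the rational points of a proper hyperbolic curve over a number field are the splittings of its \'etale fundamental group. The nilpotent quotients of the geometric fundamental group are the ones most accessible to Galois cohomology, and one would like to know whether they already suffice. Ellenberg \cite{El} used them to define a sequence of obstructions to a point of the Jacobian lying on the curve. Wickelgren \cite{Wi} studied the first two of these for $\bP^1-\{0,1,\infty\}$, showed that the $2$-nilpotent quotient is not enough, and raised the possibility that the full pro-nilpotent quotient, even at the prime $2$ alone, determines the points.

To state the question for proper curves, let $X$ be a smooth, proper, geometrically connected curve of genus at least $2$ over a number field $k$, and let $G_k=\Gal(\kbar/k)$. Let $\pi$ be the maximal pro-$p$ quotient of $\pi_1(X_{\kbar})$, and let
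\begin{equation}\label{seq}
1\to \pi\to \pi_1^{(p)}(X)\to G_k\to 1
\end{equation}
be the resulting quotient of the homotopy exact sequence. A point of $X(k)$ gives a $\pi$-conjugacy class of continuous sections of \eqref{seq}, and distinct points give distinct classes \cite[Thm 19.1]{Mo}. Say that $X$ satisfies the \emph{pro-$p$ section conjecture} if every class arises from a point.

There are reasons to doubt that this ever happens when $X(k)\neq\emptyset$. Write $[\pi]_n$ for the lower central series. For odd $n$, the global Euler characteristic formula shows that $\rH^1(G_k,[\pi]_n/[\pi]_{n+1})$ has positive rank, so the section of a point has uncountably many deformations modulo $[\pi]_{n+1}$. Hoshi \cite{Ho} constructed curves with sections of \eqref{seq} which do not come from points, and even with infinitely many classes of sections. The positive results known to us for curves with rational points concern the generic curve, over the function field of moduli space, and are due to Hain \cite{Ha} and Luo and Watanabe \cite{LW}. For the full profinite group, the recently announced $p$-adic section conjecture \cite{OA} yields examples over $\Q$, such as modular curves. That route passes through local points at all finite places, and the corresponding pro-$p$ statement over $p$-adic fields is false \cite{Ho}.

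We show that in suitable families of twists the pro-$p$ section conjecture is nevertheless the rule. Assume that $k$ contains $\mu_p$. Let $N\geq 26$ be divisible by $p$, let $a_1,\dots,a_N\in k$ be distinct, and for $c\in k^*$ let $X_c$ be the smooth proper model of
\[
y^p=c\,(z-a_1)\cdots(z-a_N).
\]
Its genus is $(p-1)(N-2)/2$, and it has a rational point $W_i$ over each $a_i$. Call $(a_1,\dots,a_N)$ \emph{generic} if the elements $a_i-a_j$, $i<j$, are linearly independent in the $\F_p$-vector space $k^*/\pm (k^*)^p$. The tuples which are not generic form a thin set, so generic tuples are Zariski dense by Hilbert's irreducibility theorem. The main results are the following.

\smallskip
\noindent{\bf Theorem \ref{thmQ}.} {\em Let $k=\Q$ and $p=2$, and let $(a_1,\dots,a_N)$ be generic. For $100\%$ of squarefree integers $c$, ordered by absolute value, every section of $\pi_1^{(2)}(X_c)\to G_\Q$ is conjugate to the section of exactly one $W_i$. In particular, $X_c$ satisfies the pro-$2$ section conjecture.}

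\smallskip
\noindent{\bf Theorem \ref{thmk}.} {\em For any $p$, any number field $k\supset\mu_p$, and any generic $(a_1,\dots,a_N)$, the pro-$p$ section conjecture holds for $X_c$ for infinitely many $c\in k^*/(k^*)^p$. More precisely, it holds with probability tending to $1$ when $c$ is a product of $r$ random primes and $r\to\infty$.}

\smallskip
We know of no earlier example of a proper hyperbolic curve over a number field which has a rational point and satisfies the pro-$p$ section conjecture. That almost all quadratic twists of a hyperelliptic curve have only Weierstrass points is proved in \cite{QF}; the issue here is to exclude all other sections. We make no assumption on Mordell--Weil or Tate--Shafarevich groups, and we do not use \cite{OA}. The bound $N\ge 26$ and the genericity are requirements of the method. The question in \cite{Wi} about $\bP^1-\{0,1,\infty\}$ itself is not addressed.

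Section \ref{sec2} shows that at a prime dividing $c$, any section is locally conjugate to the section of some $W_i$. The problem is then to pass from conjugacy at finitely many primes to global conjugacy. For profinite sections, Porowski \cite{Po} proved such a principle with a set of primes of density one. In Section \ref{sec3} we find two Galois elements, which one can picture as moving two of the branch points around the others, whose leading terms act freely on a graded group algebra. Section \ref{sec4} deduces that one finite set of primes controls all levels of the nilpotent tower at once, and gives a criterion for the pro-$p$ section conjecture in terms of residue symbols and Frobenius classes (Theorem \ref{criterion}). Section \ref{sec5} verifies the criterion for most $c$.

\section{$\pi_1$ sections for cyclic covers of $\bP^1$}\label{sec2}

Fix $p$, $k$ and a generic tuple as above. Identify $\mu_p$ with $\Z/p$, and write $\{a\}:G_k\to\Z/p$ for the Kummer character of $a\in k^*$. Put $\kappa_{ij}=\{a_i-a_j\}$, and for distinct indices put
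\[
\rho(i,i';j,l)=\frac{(a_i-a_j)(a_{i'}-a_l)}{(a_i-a_l)(a_{i'}-a_j)} .
\]
By genericity, no such cross ratio is a $p^{th}$ power.

Fix a finite set $S$ of places, containing those above $p$ and $\infty$, such that the ring $\mathcal O_S$ of $S$-integers is a principal ideal domain, $a_i\in \mathcal O_S$, and $a_i-a_j\in\mathcal O_S^*$. Let $G_S$ be the Galois group of the maximal extension of $k$ unramified outside $S$. Subgroups of profinite groups are understood to be closed.

\subsection{The orbifold group and the Galois action}

Take the maximal pro-$p$ quotient of $\pi_1(\bP^1_{\kbar}-\{a_1,\dots,a_N\},\infty)$, and divide by the $p^{th}$ powers of the inertia groups. The result is the pro-$p$ group
\[
\Pi=\langle x_1,\dots,x_N \mid x_i^p=1,\ x_1\cdots x_N=1\rangle ,
\]
where $x_i$ generates an inertia group over $a_i$. The base point identifies the corresponding quotient of the arithmetic fundamental group with $\Pi\rtimes G_k$. For an index $b$, let $\Pi_b$ be the quotient of $\Pi$ by the normal closure of $x_b$. It is the analogous group with $a_b$ omitted.

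The cover $X_c\to\bP^1$ corresponds to the character $\Pi\rtimes G_k\to\Z/p$ which sends each $x_i$ to $1$ and restricts to $\{c\}$ on $G_k$. Its kernel is $\pi_1^{(p)}(X_c)$, and $\pi$ has index $p$ in $\Pi$. We write a section as $s(\sigma)=h(\sigma)\sigma$ with $h(\sigma)\in \Pi$.

An open subgroup $U$ of $\Pi$ or $\Pi_b$ is the pro-$p$ fundamental group of a proper hyperbolic orbifold curve $Y_U$ whose cone points have order $p$. If there are no cone points, then $U$ is a pro-$p$ surface group, hence torsion free. This applies to $\pi$ and to the Frattini subgroups of $\Pi$ and $\Pi_b$.

\begin{lemma}\label{torsion}
In $\Pi$ and in $\Pi_b$, every subgroup of order $p$ is conjugate to some $\langle x_i\rangle$ and is its own normalizer. A subgroup consisting of torsion elements has order $1$ or $p$, and injects into the abelianization.
\end{lemma}

\begin{proof}
Let $g$ have order $p$. For each open normal $V$, the group $\langle g\rangle V$ has torsion, so it contains a nontrivial inertia group. By compactness, so does $\langle g\rangle$.

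Suppose $g\notin\langle x_i\rangle$ normalizes $\langle x_i\rangle$. Choose an open subgroup $U$ containing $x_i$ but not $g$. The point of the universal pro-$p$ cover with inertia group $\langle x_i\rangle$ and its translate by $g$ map to distinct cone points of $Y_U$, whose inertia groups have the same image in $\rH_1(U,\F_p)$. We may assume that $Y_U$ has at least three cone points: otherwise it has positive genus, and we pass to an \'etale $\Z/p$-cover of the underlying curve. The only relation among the classes of the cone points in $\rH_1(U,\F_p)$ is that their sum vanishes, so we have a contradiction.

Finally, a torsion subgroup meets the Frattini subgroup trivially. It is therefore elementary abelian, and has order at most $p$ by the statement on normalizers.
\end{proof}

Thus the decomposition group containing $x_i$ is the normalizer of $\langle x_i\rangle$ in $\Pi\rtimes G_k$. It is a central extension of $G_k$ by $\langle x_i\rangle$, since $\mu_p\subset k$. Its intersection with $\pi_1^{(p)}(X_c)$ is the image of the section
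\[
s_i(\sigma)=h_i(\sigma)\sigma
\]
of $W_i$. Changing $c$ multiplies $s_i(\sigma)$ by a power of $x_i$. As $\Pi=\pi\langle x_i\rangle$ and $x_i$ commutes with $s_i$, a section which is $\Pi$-conjugate to $s_i$ is also $\pi$-conjugate to it.

The $p^{th}$ root of $(z-a_j)/(z-a_l)$ defines a character $\theta_{jl}$ of $\Pi\rtimes G_k$. It sends $x_j$ to $1$ and $x_l$ to $-1$, and kills $G_k$ and the other $x_i$. Evaluating the function at $a_i$ gives
\begin{equation}\label{theta}
\theta_{jl}\circ s_i=\kappa_{ij}-\kappa_{il}\qquad (j,l\neq i).
\end{equation}
In particular, the $s_i$ are pairwise non-conjugate. Equation \eqref{theta} also determines $h_i$ in $\Pi^{\ab}/\langle x_i\rangle$. Since $s_i(\sigma)$ commutes with $x_i$, we obtain
\begin{equation}\label{action}
\sigma(x_i)=h_i(\sigma)^{-1}x_i\,h_i(\sigma),\qquad
h_i(\sigma)=\prod_{j\ne i}x_j^{\kappa_{ij}(\sigma)}\ \text{ in }\Pi^{\ab}/\langle x_i\rangle .
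\end{equation}

\subsection{Local sections}

For $v\notin S$, let $G_v\subset G_k$ be a decomposition group. The points $a_1,\dots,a_N,\infty$ remain distinct modulo $v$. By specialization of the prime-to-$v$ fundamental group \cite[XIII]{SGA}, the inertia subgroup of $G_v$ acts trivially on $\Pi$, and $\Pi\rtimes\hat\Z$ is the corresponding group over the residue field. The same holds for $\Pi_b$. The next lemma is a version of Nakamura's weight argument \cite{Na}.

\begin{lemma}\label{weights}
Let $\varphi$ in $\Pi\rtimes\hat\Z$ or $\Pi_b\rtimes\hat\Z$ lie over the Frobenius of a finite extension $\F_q$ of the residue field of $v$. If an element $g$ of $\Pi$, respectively $\Pi_b$, satisfies $\varphi g\varphi^{-1}=g$ or $\varphi g\varphi^{-1}=g^q$, then $g$ is torsion.
\end{lemma}

\begin{proof}
If not, replace $g$ by $g^p$, which lies in the Frattini subgroup. Choose a characteristic open subgroup $V$ of the Frattini subgroup with $g\notin V$, and put $U=\langle g\rangle V$. Then $U\rtimes\langle\varphi\rangle$ is the geometrically pro-$p$ fundamental group of a smooth proper curve over $\F_q$, and $U^{\ab}$ is the Tate module of its Jacobian. The image of $g$ in $U^{\ab}$ is nonzero, and is an eigenvector of Frobenius with eigenvalue $1$ or $q$. By Weil, all eigenvalues have absolute value $\sqrt q$.
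\end{proof}

Let
\[
T=\{v\notin S : v(c)\not\equiv 0 \bmod p\}.
\]

\begin{proposition}\label{local}
Let $s(\sigma)=h(\sigma)\sigma$ be a section for $X_c$, and let $v\notin S$. If $v\notin T$, then $h$ is trivial on inertia at $v$. If $v\in T$, then $s|_{G_v}$ is conjugate to $s_i|_{G_v}$ for a unique $i$, called the type of $v$.
\end{proposition}

\begin{proof}
On inertia, $h$ is a homomorphism, and it factors through the tame quotient $\Z_p(1)$. Choose a generator $\tau$ with $\{a\}(\tau)=v(a)$ for all $a$, and put $g=h(\tau)$. Conjugation by $s(\Frob_v)$ raises $g$ to the power $Nv$, so $g$ is torsion by Lemma \ref{weights}. Since $s(\tau)\in\pi_1^{(p)}(X_c)$, the image of $g$ in $\Pi/\pi=\Z/p$ is $-v(c)$. If $v\notin T$, then $g$ lies in the torsion free group $\pi$, so $g=1$.

If $v\in T$, then $g$ is conjugate to $x_i^{-v(c)}$ by Lemma \ref{torsion}, and $i$ is determined by the image of $g$ in $\Pi^{\ab}$. Conjugate $s$ so that $g=x_i^{-v(c)}$. Then $s(G_v)$ normalizes $\langle x_i\rangle$ and lies in $\pi_1^{(p)}(X_c)$, so $s=s_i$ on $G_v$.
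\end{proof}

\section{The Galois action as derivations}\label{sec3}

Fix an index $b$, and let $G_k$ act on $\Pi$ and $\Pi_b$ \emph{by conjugation through $s_b$}. This convention is in force in Sections \ref{sec3} and \ref{sec4}. The action on $\Pi_b$ does not depend on $c$. Taking $c=1$ in Proposition \ref{local} shows that it factors through $G_S$.

Let $I$ be the augmentation ideal of $\F_p[[\Pi_b]]$, let $A=\bigoplus_n I^n/I^{n+1}$, and let $A^+$ be its part of positive degree. In this section, number the indices other than $b$ as $1,\dots,m$, where $m=N-1\geq 25$. Let $\xi_i\in A$ be the class of $x_i-1$, and write $[u,w]=uw-wu$.

Each $\sigma\in G_S$ acts trivially on $I/I^2$. Hence $\sigma-1$ induces a derivation $F(\sigma)$ of $A$ raising degrees by one, and $F(\sigma\sigma')=F(\sigma)+F(\sigma')$. By \eqref{action},
\begin{equation}\label{F}
F(\sigma)\,\xi_i=\Big[\sum_{j\neq i,b}\big(\kappa_{bj}(\sigma)-\kappa_{ij}(\sigma)\big)\xi_j,\ \xi_i\Big].
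\end{equation}
Say that a pair $(F_1,F_2)$ of endomorphisms of a vector space $M$ is \emph{free} if $F_1w_1+F_2w_2=0$ implies $w_1=w_2=0$. The purpose of this section is to prove the following.

\begin{proposition}\label{free}
There are $\sigma_1,\sigma_2\in G_S$ such that the pair $(F(\sigma_1),F(\sigma_2))$ is free on $(A^+)^{\otimes n}$ for all $n\ge1$, where derivations act on tensor products by the Leibniz rule.
\end{proposition}

\subsection{A basis of $A$}

For a finite set $J$, let $R_J=\F_p\langle \xi_j: j\in J\rangle/(\xi_j^p)$ and $Z_J=\sum_{j\in J}\xi_j$. For a connected graded algebra $R$, let $\chi(R)$ be the inverse of its Hilbert series, a power series in a variable $\lambda$. For a free product we have $\chi(R*R')=\chi(R)+\chi(R')-1$.

The next lemma says that $Z_J$ is strongly free in the sense of Anick \cite{An}. The use of such elements to compute graded group algebras is as in Labute \cite{La}.

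\begin{lemma}\label{inert}
Let $|J|\ge4$. Then $\chi(R_J/(Z_J))=\chi(R_J)+\lambda$. If $C\subset R_J$ is a set of homogeneous elements mapping bijectively to a basis of $R_J/(Z_J)$, then the products $c_0Z_Jc_1\cdots Z_Jc_e$, with $e\geq 0$ and $c_i\in C$, form a basis of $R_J$.
\end{lemma}

\begin{proof}
Write $J=J'\sqcup J''$ with both parts of size at least $2$. The element $Z_{J'}$ is not nilpotent, as its powers contain alternating words in two letters. It generates a polynomial sub-Hopf algebra of $R_{J'}$, where the $\xi_j$ are primitive. So $R_{J'}$ is free over it on either side \cite[Thm 4.4]{MM}, and likewise for $J''$. Now $R_J/(Z_J)$ is the free product of $R_{J'}$ and $R_{J''}$ amalgamated along $Z_{J'}=-Z_{J''}$. When both factors are free over the amalgamated subalgebra $R_0$, one has $\chi(R'*_{R_0}R'')=\chi(R')+\chi(R'')-\chi(R_0)$; see \cite[\S5.1]{Le}. Here $\chi(R_0)=1-\lambda$, which gives the formula.

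The listed products span $R_J$ by induction on the degree. By the formula, their number in each degree is the dimension of $R_J$ in that degree.
\end{proof}

Take $J=\{1,\dots,m\}$. The algebra $\F_p[[\Pi_b]]$ is the quotient of the completion of $R_J$ by one element $\zeta=x_1\cdots x_m-1$, whose leading term is $Z_J$. By the lemma, the products $c_0\zeta c_1\cdots\zeta c_e$ form a topological basis compatible with the filtration. Those with $e\ge1$ span the ideal generated by $\zeta$. Therefore
\[
A=R_J/(Z_J).
\]

Put $t=\xi_m$. Divide $\{1,\dots,m-1\}$ into six blocks $J_0,\dots,J_5$, each of size at least $4$, and put $Z_a=Z_{J_a}$. In $A$ we have $Z_0=-t-Z_1-\dots-Z_5$. Let $B$ be the free associative algebra on $Z_1,\dots,Z_5$. It is also free on the five \emph{letters}
\[
\alpha_1=Z_1+Z_2,\quad \alpha_2=Z_3,\quad \beta_1=Z_1+Z_4,\quad \beta_2=Z_1+Z_2+Z_3+Z_5,\quad Z_1 .
\]
For $0\le a\le5$, choose $C\ni 1$ for $J_a$ as in Lemma \ref{inert}, and call its elements other than $1$ the \emph{syllables of colour $a$}. Call $t,\dots,t^{p-1}$ the syllables of colour $t$. A \emph{word} is a product
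\[
u_0c_1u_1\cdots c_ru_r \qquad (r\geq 0)
\]
of syllables $c_i$ and monomials $u_i$ in the letters, with $u_i\ne1$ whenever $c_i$ and $c_{i+1}$ have the same colour.

\begin{lemma}\label{words}
The words form a basis of $A$.
\end{lemma}

\begin{proof}
Products of letters and syllables span $A$. Adjacent syllables of colour $t$ can be merged. A product of two syllables of colour $a$ is a linear combination of single syllables and of products involving $Z_a$, and $Z_a$ is a linear combination of letters and $t$. So the words span, by induction first on the total degree of the syllables of colours $0,\dots,5$ and then on the number of syllables.

The words have the Hilbert series of the free product of $B$, the six algebras $R_{J_a}/(Z_a)$, and $\F_p[t]/(t^p)$. By Lemma \ref{inert}, its inverse is $\chi(R_J)+6\lambda-5\lambda=\chi(A)$.
\end{proof}

\subsection{Proof of Proposition \ref{free}}

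For $\nu=1,2$ and $i\in J_a$, let $\epsilon_\nu(i)=\epsilon_{\nu,a}\in\{0,1\}$ be the coefficient of $Z_a$ in the displayed formula for $\beta_\nu$. By genericity, we can choose $\sigma_\nu$ with $\{-1\}(\sigma_\nu)=0$ and with any prescribed symmetric values $\kappa_{ij}(\sigma_\nu)$. Choose them so that
\[
\sum_{j\neq b}\kappa_{bj}(\sigma_\nu)\xi_j=\alpha_\nu,\qquad
\kappa_{im}(\sigma_\nu)=-\epsilon_\nu(i),\qquad \kappa_{ij}(\sigma_\nu)=0\qquad (i,j<m).
\]
By \eqref{F}, the derivation $F_\nu=F(\sigma_\nu)$ satisfies
\[
F_\nu\xi_i=[\alpha_\nu+\epsilon_\nu(i)\,t,\ \xi_i]\quad(i<m),\qquad F_\nu t=[\alpha_\nu+\beta_\nu,\ t].
\]

Grade the vector space $A$ by the total power of $t$ in a word. Then $F_\nu=E_\nu+D_\nu$, where both operators are computed on words by the Leibniz rule, as follows. The operator $E_\nu$ acts by $[\alpha_\nu+\beta_\nu,-]$ on syllables of colour $t$, and by $[\alpha_\nu,-]$ on letters and on the other syllables. It preserves the sequence of syllables. The operator $D_\nu$ kills $t$, and acts by $\epsilon_{\nu,a}[t,-]$ on $Z_a$ and on syllables of colour $a$. It raises the $t$-degree by one.

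\emph{Step 1: $(E_1,E_2)$ is free on the span of the words with a given nonempty sequence of syllables.} Write such a word as $uw$, where $u=u_0$ and $w$ begins with $c_1$. Then
\[
E_\nu(uw)=\alpha_\nu uw+e\,u\beta_\nu w+uw',
\]
where $w'$ is a combination of words beginning with $c_1$, and $e$ is $1$ if $c_1$ has colour $t$ and $0$ otherwise. Let $(w_1,w_2)\neq0$. If $e=0$, consider the words in $w_1,w_2$ for which $u$ is longest. The resulting terms $\alpha_\nu uw$ of $E_1w_1+E_2w_2$ cannot cancel. If $e=1$, consider instead those for which $u$ contains the largest number of letters $\beta_1,\beta_2$. The resulting terms $u\beta_\nu w$ cannot cancel. In the latter case we see moreover that
\begin{equation}\label{beta}
\text{some word occurring in $E_1w_1+E_2w_2$ contains $\beta_1$ or $\beta_2$.}
\end{equation}

The argument for $e=0$ also shows that $(E_1,E_2)$ is free on the span of the monomials of $B$ containing a letter other than $\alpha_1,\alpha_2$. Here one takes $u$ to be the longest initial segment in $\alpha_1,\alpha_2$.

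\emph{Step 2: $(F_1,F_2)$ is free on $A^+$.} Suppose $F_1w_1+F_2w_2=0$, and let $w_\nu^d$ be the component of $w_\nu$ of $t$-degree $d$. Then $E_1w_1^0+E_2w_2^0=0$. By Step 1, $w_1^0$ and $w_2^0$ lie in $\F_p\langle\alpha_1,\alpha_2\rangle$, and
\begin{equation}\label{cyc}
[\alpha_1,w_1^0]+[\alpha_2,w_2^0]=0 .
\end{equation}
On this subalgebra we have
\[
D_1\alpha_1=[t,Z_1],\qquad D_1\alpha_2=0,\qquad D_2=[t,-].
\]
Hence $D_1w_1^0+D_2w_2^0$ is a combination of words with the single syllable $t$ and with no letter $\beta_\nu$. It equals $-E_1w_1^1-E_2w_2^1$. Projecting onto the words with the single syllable $t$ and using \eqref{beta}, we find
\[
D_1w_1^0+[t,w_2^0]=0 .
\]
Each occurrence of $\alpha_1$ in a monomial $u\alpha_1u'$ of $w_1^0$ contributes the word $utZ_1u'$ to this sum, and that word arises in no other way. So $w_1^0\in\F_p[\alpha_2]$. Then $[t,w_2^0]=0$, and $w_2^0=0$ because it has no constant term. Now \eqref{cyc} gives $w_1^0=0$.

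If $(w_1,w_2)\neq0$, its lowest component therefore has $t$-degree $d\geq1$. It satisfies $E_1w_1^d+E_2w_2^d=0$, contradicting Step 1.

\emph{Step 3.} Given a relation in $(A^+)^{\otimes n}$, take the components whose first tensor factor has the largest degree. They satisfy a relation for $(F_1\otimes1,F_2\otimes1)$, so they vanish by Step 2. \qed

\section{From local to global sections}\label{sec4}

Let $k_1$ be the maximal elementary abelian $p$-extension of $k$ unramified outside $S$. Let $k_2$ be the maximal elementary abelian $p$-extension of $k_1$ unramified outside $S$. Both are finite Galois extensions of $k$, independent of $c$, and $k_1$ is generated by the $p^{th}$ roots of $\mathcal O_S^*$.

Call a prime $v\notin S$ \emph{$b$-degenerate} if there is an $i\ne b$ such that $\rho(b,i;j,l)$ is a $p^{th}$ power modulo $v$ for all $j,l$. By genericity, these primes have density at most $(N-1)p^{3-N}<10^{-5}$. Let $\Delta_b$ be the set of $b$-degenerate primes in $T$.

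\begin{definition}\label{rigid}
Say that $c$ is \emph{rigid} if the following three conditions hold.
\begin{enumerate}
\item[(R1)] Every element of $\Gal(k_2/k)$ is a Frobenius element at a prime of $T$.
\item[(R2)] Let $T=T_1\sqcup\dots\sqcup T_N$, and let $e_1,\dots,e_N\in k^*/(k^*)^p$. Suppose that, modulo $p$, the valuation $v(e_j)$ is $-v(c)$ for $v\in T_j$ and $0$ for all other $v\notin S$. Suppose also that
\begin{equation}\label{descent}
e_j/e_l=(a_i-a_j)/(a_i-a_l)\quad\text{in } k_v^*/(k_v^*)^p\qquad (v\in T_i,\ \ j,l\neq i).
\end{equation}
Then only one $T_i$ is nonempty.
\item[(R3)] For each $b$, a character $G_k\to\Z/p$ which is unramified outside $S\cup\Delta_b$ and trivial on $G_v$ for all $v\in T-\Delta_b$ is unramified outside $S$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{criterion}
If $c$ is rigid, then every section of $\pi_1^{(p)}(X_c)\to G_k$ is conjugate to exactly one of $s_1,\dots,s_N$.
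\end{theorem}

We compare a given section with $s_b$ first in $\Pi_b$, and then in the kernel of $\pi\to\Pi_b$. Both steps use the following subsection.

\subsection{Testing cocycles at finitely many primes}

Let $P$ be the plane of derivations spanned by the pair of Proposition \ref{free}. Any basis of $P$ is again a free pair, and any nonzero element of $P$ is injective on $(A^+)^{\otimes n}$. Call $v\in T$ a \emph{test prime} if $F(\Frob_v)\in P-\{0\}$. If $v$ is $b$-degenerate, then $F(\Frob_v)$ kills some $\xi_i$, by \eqref{F} and the relation $\sum\xi_j=0$. So the test primes lie in $T-\Delta_b$.

\begin{proposition}\label{test}
Assume {\rm(R1)}. Let $M$ be either $\Pi_b$ or a closed $G_S$-submodule of a completed tensor power $I^{\hot n}$, $n\geq1$. A class in $\rH^1(G_S,M)$ which is trivial at all test primes is trivial.
\end{proposition}

\begin{remark}
This resembles the lemma of Faltings \cite{Fa} that finitely many Frobenius traces determine a semisimple Galois representation of given dimension and ramification. There the set of primes grows with the dimension. Here freeness makes one set serve for all the nilpotent quotients.
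\end{remark}

\begin{proof}
Filter $\Pi_b$ by $M_d=\{g: g-1\in I^d\}$. Filter a submodule of $I^{\hot n}$ by total $I$-adic degree. We write $M$ multiplicatively in both cases. Then $M=M_1$, and $\gr M$ embeds in $A^+$ or $(A^+)^{\otimes n}$. If $g\in M_d$ has class $\bar g$, then $g^{-1}\sigma(g)$ lies in $M_{d+1}$ and has class $F(\sigma)\bar g$.

Let $G'=F^{-1}(P)$. It is a normal subgroup of $G_S$ containing the subgroup that fixes $k_1$. Let $\gamma$ be a cocycle representing the class, and suppose $\gamma(G')\subset M_d$. Then $\gamma$ induces a homomorphism $\bar\gamma:G'\to\gr_dM$. Its target is elementary abelian, so $\bar\gamma(\sigma)$ depends only on the image of $\sigma$ in $\Gal(k_2/k)$.

Let $\sigma\in G'$ with $F(\sigma)\ne0$. By (R1), there is a Frobenius element $\varphi$ at a test prime with the same image in $\Gal(k_2/k)$. By hypothesis $\gamma(\varphi)=g^{-1}\varphi(g)$ for some $g\in M$. Since $F(\varphi)$ is injective and $\gamma(\varphi)\in M_d$, we have $g\in M_{d-1}$, where $M_0=M$. Hence
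\[
\bar\gamma(\sigma)=F(\sigma)\,\delta(\sigma)\quad\text{for a unique }\delta(\sigma)\in\gr_{d-1}M .
\]
If $F(\sigma)$ and $F(\sigma')$ are linearly independent, the additivity of $\bar\gamma$ and $F$ gives
\[
F(\sigma)\big(\delta(\sigma)-\delta(\sigma\sigma')\big)+F(\sigma')\big(\delta(\sigma')-\delta(\sigma\sigma')\big)=0,
\]
so $\delta(\sigma)=\delta(\sigma')$ by freeness. Given two nonzero elements of $P$, there is a third independent of each. Thus $\delta$ is constant. The elements with $F(\sigma)\neq0$ generate $G'$, so $\bar\gamma(\sigma)=F(\sigma)\delta$ on all of $G'$. Lift $\delta$ to $g\in M_{d-1}$. The cohomologous cocycle $g\gamma(\sigma)\sigma(g)^{-1}$ maps $G'$ into $M_{d+1}$.

These corrections converge, so we may assume that $\gamma$ is trivial on $G'$. As $G'$ is normal, $\gamma$ then takes values in $M^{G'}$. This group is trivial because the nonzero elements of $P$ are injective on $\gr M$.
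\end{proof}

\subsection{The kernel of $\pi\to\Pi_b$}

Let $K$ be this kernel.

\begin{lemma}\label{layers}
There are $G_k$-stable normal subgroups $K=K_0\supset K_1\supset\cdots$, with trivial intersection, such that each $K_j/K_{j+1}$ embeds $G_k$-equivariantly in $I^{\hot n}$ for some $n\geq1$.
\end{lemma}

\begin{proof}
The group $K$ has infinite index in the pro-$p$ surface group $\pi$. Restriction from an open subgroup of $\pi$ to a smaller one kills $\rH^2(-,\F_p)$. So $\rH^2(K,\F_p)=0$, and $K$ is a free pro-$p$ group.

Let $K'=K\rtimes\langle x_b\rangle$ be the kernel of $\Pi\to\Pi_b$. For an open normal subgroup $V$ of $\Pi_b$ contained in the Frattini subgroup, let $U\subset\Pi$ be its preimage. The cone points of $Y_U$ are indexed by $\Pi_b/V$, so there is an exact sequence
\[
0\to\F_p\to\F_p[\Pi_b/V]\to \rH_1(U,\F_p)\to\rH_1(V,\F_p)\to0 ,
\]
in which $1\in\F_p$ maps to the sum of the cone points. The outer terms vanish in the inverse limit over $V$. Since $K'$ is generated by elements of order $p$, we obtain $(K')^{\ab}\cong\F_p[[\Pi_b]]$, with $gx_bg^{-1}$ corresponding to the image of $g$. This is equivariant because $G_k$ fixes $x_b$. It follows that
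\[
K^{\ab}/(x_b-1)\cong I .
\]

As a module over $\langle x_b\rangle$, the group $K^{\ab}$ is generated by the elements $y=gx_bg^{-1}x_b^{-1}$. The relation $(yx_b)^p=1$ shows that $1+x_b+\dots+x_b^{p-1}$ kills them. So $K^{\ab}$ is a torsion free $\Z_p[\mu_p]$-module, with $x_b-1$ acting as a uniformizer. Therefore $K^{\ab}/p$ has a filtration with $p-1$ graded pieces, each equivariantly isomorphic to $I$.

By the Magnus embedding, the $n^{th}$ quotient of the Zassenhaus filtration of the free group $K$ embeds equivariantly in $(K^{\ab}/p)^{\hot n}$. The latter has a finite filtration with graded pieces $I^{\hot n}$. Refine the Zassenhaus filtration accordingly.
\end{proof}

\begin{lemma}\label{invariants}
Let $v\in T$, and let $C_v\subset \Pi_b$ be the subgroup fixed by $\Frob_v$. Then $C_v$ injects into $\Pi_b^{\ab}$, and the $\Frob_v$-invariants of $I^{\hot n}\subset\F_p[[\Pi_b^n]]$ lie in $\F_p[C_v^n]$. If $v\notin\Delta_b$, then $C_v$ and these invariants are trivial.
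\end{lemma}

\begin{proof}
Let $\varphi$ be the automorphism of $\Pi_b$ induced by $\Frob_v$. It is trivial on the Frattini quotient, so it generates a pro-$p$ group. By Lemmas \ref{weights} and \ref{torsion}, the fixed subgroup of $\varphi^{p^a}$ has order $1$ or $p$ and injects into $\Pi_b^{\ab}$. Hence $\varphi$ acts trivially on it, and it equals $C_v$ for all $a\ge 0$.

View an invariant element of $\F_p[[\Pi_b^n]]$ as a measure, and let $\Omega$ be a compact open set disjoint from $C_v^n$. Some $\varphi^{p^a}$ preserves $\Omega$. It has no fixed point on $\Omega$, hence none on the image of $\Omega$ in a sufficiently large finite characteristic quotient. All orbits in that image have size divisible by $p$, so $\Omega$ has measure $0$. Thus the measure is supported on $C_v^n$.

If $C_v\neq1$, then by Lemma \ref{torsion} the image of $s_b(\Frob_v)$ in $\Pi_b\rtimes G_k$ is conjugate to an element of $\langle x_i\rangle s_i(\Frob_v)$ for some $i\neq b$. Applying $\theta_{jl}$ for $j,l\neq b,i$ and using \eqref{theta} shows that $v$ is $b$-degenerate. If $C_v=1$, then $\F_p[C_v^n]\cap I^{\hot n}=0$.
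\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

Let $s$ be a section, and let $T_i\subset T$ be the set of primes of type $i$. Choose $e_1$ with the valuations required in (R2), and define $e_j$ by $\{e_j/e_1\}=\theta_{j1}\circ s$. By Proposition \ref{local} and its proof, together with \eqref{theta}, the $e_j$ satisfy the hypotheses of (R2). So all primes of $T$ have the same type $b$.

Put $\gamma(\sigma)=s(\sigma)s_b(\sigma)^{-1}$. This is a cocycle with values in $\pi$. It is trivial on inertia outside $S\cup T$, and for $v\in T$ there is $g_v\in\Pi$ with
\begin{equation}\label{gv}
\gamma(\sigma)=g_v^{-1}\sigma(g_v)\qquad(\sigma\in G_v).
\end{equation}
These properties persist when $s$ is conjugated by an element of $\Pi$.

The action on $\Pi_b$ is unramified outside $S$. By \eqref{gv}, the image of $\gamma$ in $\Pi_b$ is therefore trivial on inertia at $T$ as well, and is a cocycle of $G_S$. It is a coboundary by Proposition \ref{test}. After conjugating $s$, we may assume that $\gamma$ takes values in $K$.

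Suppose inductively that $\gamma$ takes values in $K_j$. Let $\gamma_j$ be its image in $M=K_j/K_{j+1}\subset I^{\hot n}$.

Let $v\in T-\Delta_b$. The image of $g_v$ in $\Pi_b$ is fixed by $G_v$, so it is trivial by Lemma \ref{invariants}. Multiplying $g_v$ on the left by a power of $x_b$ does not affect \eqref{gv}, so we may take $g_v\in K$. Its image in $K/K_j$ is fixed by $G_v$. By Lemmas \ref{layers} and \ref{invariants}, no layer of $K$ has nontrivial invariants, so $g_v\in K_j$. Thus the class of $\gamma_j$ is trivial at $v$, and in particular $\gamma_j$ is unramified at $v$.

Now let $v\in\Delta_b$. On inertia at $v$, the cocycle $\gamma_j$ is a homomorphism. Its values are fixed by $\Frob_v$ because $Nv\equiv1\bmod p$, so they lie in $\F_p[C_v^n]$. Compose $\gamma_j$ with the map from $M$ to $\F_p[(\Pi_b^{\ab})^n]$, on which $G_k$ acts trivially. The result is a homomorphism which is unramified outside $S\cup\Delta_b$ and trivial at $T-\Delta_b$. By (R3), it is unramified at $v$. Since $\F_p[C_v^n]$ injects into $\F_p[(\Pi_b^{\ab})^n]$, the cocycle $\gamma_j$ is itself unramified at $v$.

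So $\gamma_j$ is a cocycle of $G_S$ whose class is trivial at the test primes. By Proposition \ref{test}, conjugating $s$ by an element of $K_j$ makes $\gamma$ take values in $K_{j+1}$. The product of these conjugations converges, and conjugates $s$ to $s_b$. Uniqueness of $b$ was noted after \eqref{theta}. \qed

\section{Most twists are rigid}\label{sec5}

A partition of $T$ into $t$ nonempty parts offers $t$ choices for each prime, while \eqref{descent} imposes about $t-1$ residue conditions at each prime. Both proofs below rest on this count.

\subsection{Twists by random primes}

We use the way of sampling twists introduced by Swinnerton-Dyer \cite{SD}. Choose primes $v_1,\dots,v_r\notin S$ one after another. Given $v_1,\dots,v_{n-1}$, the probability of a Chebotarev condition on $v_n$ is its natural density.

\begin{theorem}\label{thmk}
With probability tending to $1$ as $r\to\infty$, every generator $c$ of the ideal $v_1\cdots v_r$ of $\mathcal O_S$ is rigid, so that $X_c$ satisfies the pro-$p$ section conjecture.
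\end{theorem}

\begin{proof}
Condition (R1) holds with probability tending to $1$. Let $\varphi_n$ be the Frobenius of $v_n$ in $\Gal(k_1/k)$. By class field theory, this group is the quotient of $\prod_{w\in S}k_w^*/(k_w^*)^p$ by $\mathcal O_S^*$. We can therefore choose a generator $\varpi_n$ of $v_n$ whose image in the product depends only on $\varphi_n$. Put $\ell_{mn}=\{\varpi_m\}(\Frob_{v_n})$. By Chebotarev's theorem, the $\varphi_n$ and the $\ell_{mn}$ with $m<n$ are independent and uniformly distributed. By Hilbert reciprocity, $\ell_{nm}-\ell_{mn}$ depends only on $\varphi_m$ and $\varphi_n$.

Condition on the $\varphi_n$. By the law of large numbers, we may assume that $|\Delta_b|\le r/4$ for all $b$, and that each cross ratio is a non-residue modulo at least $r/3$ of the primes.

Consider a partition with $t\geq2$ nonempty parts. In (R2) we have $e_j=u_j\prod_{v_m\in T_j}\varpi_m^{-1}$, with boundedly many choices for the $u_j\in\mathcal O_S^*/(\mathcal O_S^*)^p$. If some $T_l$ is empty, then \eqref{descent} prescribes all row and column sums of the block of $(\ell_{mn})$ indexed by any two nonempty parts $T_i,T_j$. For one block this has probability at most $p^{1-|T_i|-|T_j|}$. For all blocks together it has probability $O(p^{-(t-1)r})$. If $t=N$, the sums at each prime are prescribed up to a common constant, and the probability is $O(p^{-(N-2)r})$.

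There are $O(t^r)$ partitions, so those with $t\geq3$ contribute $O((3/4)^r)$ in total. If $t=2$, let $T_i,T_{i'}$ be the nonempty parts and let $j,l$ be two other indices. When $\rho(i,i';j,l)$ is a non-residue modulo $v_n$, the class $u_j/u_l$ determines which part contains $v_n$. So only $O(2^{2r/3})$ partitions need be considered, and they contribute $O(2^{2r/3}p^{-r})$. This proves (R2).

A character violating (R3) is the Kummer character of a unit times a nontrivial product of powers of the $\varpi_m$ with $v_m\in\Delta_b$. There are $O(p^{r/4})$ of these. Each is trivial at all of $T-\Delta_b$ with probability at most $p^{-3r/4}$. This proves (R3). Now apply Theorem \ref{criterion}.
\end{proof}

\subsection{Quadratic twists over $\Q$}

\begin{theorem}\label{thmQ}
Let $k=\Q$ and $p=2$. All but $o(x)$ of the squarefree integers $c$ with $|c|\le x$ are rigid. For these $c$, the conjugacy classes of sections of $\pi_1^{(2)}(X_c)\to G_\Q$ are exactly those of the $N$ Weierstrass points.
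\end{theorem}

\begin{proof}
We use the Tur\'an--Kubilius inequality, the upper bound sieve and the Brun--Titchmarsh inequality; see \cite{Te}. Rigidity depends only on the product $n\le x$ of the primes in $T$, and each $n$ arises from boundedly many $c$. Put $L=\log\log x$, and call $\log\log q$ the \emph{position} of a prime $q$. Call $q$ \emph{small} if its position is at most $L/10$. Units $u,u_j\in\mathcal O_S^*$ are taken modulo squares.

By the theorems of Tur\'an--Kubilius and Chebotarev, we may discard $o(x)$ values of $n$ and assume the following. For each conjugation invariant subset of $\Gal(k_2/\Q)$, of density $\delta$, the number of prime factors of $n$ with Frobenius in the subset and position at most $y$ is $\delta y+o(L)$, uniformly for $0\le y\le L$. Then (R1) holds, $|T|\le2L$, and $|\Delta_b|\le L/100$.

A failure of (R2) is given by a partition with at least two nonempty parts, and classes $e_j=u_j\prod_{q\in T_j}q$. A failure of (R3) is given by a class $ud$, where $d>1$ is a product of primes in $\Delta_b$. There are three cases.

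\smallskip
\emph{Case 1: {\rm(R2)} fails and all primes outside one part $T_b$ are small, or {\rm(R3)} fails and all prime factors of $d$ are small.} In either situation there are a unit $u$ and a divisor $d>1$ of $n$, composed of small primes, such that $ud$ is a square modulo every prime of $T-\Delta_b$ which is not small. For (R2), take $d=\prod_{q\in T_j\cup T_l}q$, with $j,l\ne b$ distinct and $T_j$ nonempty.

Fix $b$, $u$ and $d$, and let $\psi$ be the nonprincipal quadratic character of $ud$. We have $\log d\le 2Le^{L/10}$. The Dirichlet $L$-function of $\psi$ at $1+1/\log x$ is $O(\log d)$, so
\[
\sum_{q\le x}\psi(q)/q\le L/10+o(L).
\]
Hence the primes $q\le x$ with $\psi(q)=-1$ have reciprocal sum at least $9L/20-o(L)$. After removing the small and the $b$-degenerate primes, the sum is still at least $L/3$. None of the remaining primes divides $n$. By the sieve, there are $O(xe^{-L/3}/d)$ such $n$. Since $\sum_d1/d=O(e^{L/10})$, this case contributes $o(x)$.

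\smallskip
In the other two cases we use the following consequence of the Brun--Titchmarsh inequality. Let $\mathcal P(R)$ be the number of primes in $[R,2R)$, for $R\geq 2$.
\begin{quote}
$(*)$ Given $w\le 2L$ odd primes $q\le R^{1/(4L)}$, the number of primes $r\in[R,2R)$ with prescribed Legendre symbols $(\frac rq)$ is $O(2^{-w}\mathcal P(R))$.
\end{quote}
Indeed, the product of the $q$ is at most $R^{1/2}$. Note also that $n$ has only $o(L)$ prime factors between $R^{1/(4L)}$ and $2R$, as their positions lie in an interval of length $O(\log L)$.

\smallskip
\emph{Case 2: {\rm(R3)} fails and the largest prime factor $r$ of $d$ is not small.} Let $R$ be the power of $2$ with $R\le r<2R$. Fix $b$, $u$, $R$, $n/r$ and $d/r$. Given $n/r$, there are at most $2^{L/100}$ choices of $d/r$. The symbol $(\frac rq)$ is now prescribed for all $q\in T-\Delta_b$, and at least $L/20$ of these primes are at most $R^{1/(4L)}$. By $(*)$, the contribution is
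\[
\ll 2^{L/100-L/20}\sum_R \mathcal P(R)\,x/R\ll 2^{-L/25}xL=o(x).
\]

\smallskip
\emph{Case 3: {\rm(R2)} fails and at least two parts contain a prime which is not small.} Let $r_j$ be the largest prime of $T_j$, when $T_j$ is nonempty. At the cost of a bounded factor, renumber so that the empty parts come first and the $r_j$ increase. Let $R_j$ be the power of $2$ with $R_j\le r_j<2R_j$, and put $R_j=0$ for empty parts. Fix $n'=n/\prod r_j$, the $R_j$ and the $u_j$.

We count the possibilities by assigning the primes $q\mid n'$ to parts in increasing order. The $r_j$ are chosen in order of $j$, each as soon as all prime factors of $n'$ below $2R_j$ have been assigned. Let
\[
t(q)=\#\{j: q<2R_j\}.
\]
There are at most $t(q)$ choices for the part containing $q$. If $t(q)=2$ and $\rho(N-1,N;1,2)$ is a non-residue modulo $q$, there is at most one choice, because $e_1/e_2$ is already known.

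Let $j\geq3$ with $T_j$ nonempty, and let $w_j$ be the number of primes $q\mid n'$ outside $T_j$ with $q\le R_j^{1/(4L)}$. For each such $q$, equation \eqref{descent} with $l=1$ or $l=2$ prescribes $(\frac{r_j}q)$. By $(*)$, there are $O(2^{-w_j}\mathcal P(R_j))$ choices of $r_j$. Whatever choices are made,
\[
\sum_j w_j\ \geq\ \sum_{q\mid n'}\big(\min(t(q),N-2)-1\big)-o(L).
\]
So the number of possibilities is at most $2^{o(L)}\prod_j\mathcal P(R_j)$, the product being over the nonempty parts, times one factor for each $q\mid n'$. That factor is the number of choices for $q$ multiplied by $2^{1-\min(t(q),N-2)}$. It is always at most $1$. It is at most $3/4$ if $t(q)\geq3$, or if $t(q)=2$ and the cross ratio above is a non-residue.

Every small $q$ has $t(q)\geq2$, and the cross ratio is a non-residue modulo $L/20+o(L)$ of them. Summing over $n'$ and the $R_j$, the contribution is
\[
\ll (3/4)^{L/20}\,2^{o(L)}\,xL^N=o(x).
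\]
This proves the first assertion. The second follows from Theorem \ref{criterion}.
\end{proof}

\end{document}
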